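\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ip}[2]{\left\langle #1\,,\,#2\right\rangle}
\newcommand{\bz}{\mathbb Z}
\newcommand{\br}{\mathbb R}
\newcommand{\bc}{\mathbb C}
\newcommand{\bn}{\mathbb N}
\newcommand{\bff}{\mathbb F}
\newcommand{\ins}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\begin{document}

\title[Fourier bases that cannot be computed]{Self-similar measures whose Fourier bases cannot be computed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a self-similar measure, with integer scale and integer digits, which has orthonormal bases of exponentials, none of which can be listed by an algorithm. More generally, in one fixed dimension, we associate to every effectively closed set a self-similar measure whose spectra compute points of the set and are computed by them. It follows that spectrality cannot be characterized by the existence of any finite certificate. The construction replaces the scalar weights of a row coisometry by projections, built from a representation of a Cuntz algebra and a walk on an infinite graph.
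\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\begin{definition}\label{de1.1}
Let $N\geq2$ be an integer and let $B\subset\bz^d$ be finite. The {\it self-similar measure} $\mu(N,B)$ is the distribution of $\sum_{k\geq1}N^{-k}b_k$, where the {\it digits} $b_k$ are independent and uniformly distributed in $B$. We write $e(t)=e^{2\pi it}$ and $e_\lambda(x)=e(\lambda\cdot x)$. A set $\Lambda\subset\br^d$ is a {\it spectrum} of a probability measure $\mu$ if $(e_\lambda)_{\lambda\in\Lambda}$ is an orthonormal basis of $L^2(\mu)$. A measure which has a spectrum is {\it spectral}.
\end{definition}

Since the first singular example was found by Jorgensen and Pedersen \cite{JP98}, two problems have guided the subject: to determine which self-similar measures are spectral, and to construct their spectra. The basic tool is the {\it Hadamard triple} $(N,B,L)$, where $L\subset\bz^d$ and the matrix $|B|^{-1/2}(e(b\cdot l/N))_{b\in B,l\in L}$ is unitary. After work of Strichartz \cite{Str00} and of \L aba and Wang \cite{LW02}, the following was proved in all dimensions.

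\begin{theorem}\cite{DHL19}
If $(N,B,L)$ is a Hadamard triple, then $\mu(N,B)$ is spectral.
\end{theorem}

The converse is false, and more general finite structures have been proposed in place of Hadamard triples, notably the product forms of An and Lai \cite{AL23}. Necessary conditions for spectrality have been obtained recently in \cite{ALW26,CLZ26,Li26}. The known constructions start from a finite amount of data and generate a spectrum from it by a recursion. We show that no construction of this kind, nor any other algorithm, can cover all spectral self-similar measures.

\begin{definition}\label{de1.2}
For a Turing machine $M$, let $\mathcal P_M$ be the set of sequences $\omega\in\{0,1\}^{\bn}$ such that $M$, started with $\omega$ on its tape, never halts. The sets $\mathcal P_M$ are the {\it effectively closed} sets, also called $\Pi^0_1$ classes.

An oracle {\it computes} a countable set $\Lambda\subset\br^d$ if, for some one-to-one enumeration $(\lambda_k)$ of $\Lambda$, an algorithm with access to the oracle can approximate any given $\lambda_k$ to any given precision. The set is {\it computable} if no oracle is needed.
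\end{definition}

Our main result says that the problem of finding a Fourier basis on a self-similar set contains the problem of finding a point in an arbitrary effectively closed set.

\begin{theorem}\label{thmain}
Let $d=5186$. There is an algorithm which associates to each Turing machine $M$ an integer $N$ and a set $B\subset\{0,\dots,N-2\}^d$ such that:
\begin{enumerate}
\item[(i)] every oracle that computes a spectrum of $\mu(N,B)$ computes a point of $\mathcal P_M$;
\item[(ii)] every point of $\mathcal P_M$ computes a spectrum of $\mu(N,B)$, contained in $\bz^d$.
\end{enumerate}
In particular, $\mu(N,B)$ is spectral if and only if $\mathcal P_M\neq\emptyset$.
\end{theorem}

Note that part (i) applies to all spectra, with arbitrary real frequencies, and that the measures satisfy the strong separation condition.

\begin{corollary}\label{cormain}
\begin{enumerate}
\item[(i)] There is a spectral self-similar measure with no computable spectrum. Moreover, no randomized algorithm lists a spectrum of this measure with positive probability.
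\item[(ii)] The set of pairs $(N,B)$, $B\subset\bz^{5186}$, for which $\mu(N,B)$ is spectral is not recursively enumerable.
\end{enumerate}
\end{corollary}

By (ii), spectrality is not equivalent to any condition of the form ``there exists a finite object with a property that can be checked by an algorithm''. This excludes Hadamard triples for powers of $N$, product forms, and all refinements of them that keep this form. We have not tried to lower the dimension, and the proof gives no information about the line or the plane.

The analogous phenomenon for Wang tilings is due to Hanf and Myers \cite{Han74,Mye74}; see also Simpson \cite{Sim14}. We know of no earlier example for Fourier bases of self-similar measures.

In section 2 we explain how the proof grows out of the constructions with row coisometries. Section 3 contains general results on spectra of product measures. In section 4 we encode a Turing machine in a system of constraints on projections, and in section 5 we solve this system with projections spanned by exponentials. In section 6 we encode the system in a digit set and prove Theorem \ref{thmain}. Section 7 contains examples, including the proof of Corollary \ref{cormain}.

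\section{A motivation from Cuntz algebras and random walks}

From now on, the digit sets of our measures are contained in $\{0,\dots,N-2\}^d$. A point of the support of $\mu=\mu(N,B)$ then determines its digits, the map $Tx=Nx \bmod 1$ deletes the first digit, and $L^2(\mu)=\ell^2(B)\otimes L^2(\mu)$. Put
$$m_B(\xi)=\sum_{b\in B}e(b\cdot\xi),\qquad v_B(\xi)=|B|^{-1/2}\big(e(b\cdot\xi)\big)_{b\in B}\in\ell^2(B).$$
For $l\in\bz^d$, the operator $S_lf=e_l\cdot(f\circ T)$ is an isometry with range $v_B(l/N)\otimes L^2(\mu)$, and
\begin{equation}\label{eqwalk}
S_l^*e_t=|B|^{-1}m_B\big((t-l)/N\big)\,e_{(t-l)/N},\qquad(t\in\br^d).
\end{equation}
So $(N,B,L)$ is a Hadamard triple exactly when $(S_l)_{l\in L}$ is a representation of a Cuntz algebra. More generally, if
\begin{equation}\label{eqscalar}
\sum_l w_l\,v_B(l/N)v_B(l/N)^*=I,\qquad w_l\geq0,
\end{equation}
then the operators $\sqrt{w_l}\,S_l$ form a row coisometry, and by \eqref{eqwalk} their adjoints define a random walk on the frequencies. On the line, when $w_0=1$, the finite minimal invariant sets of this walk generate a Parseval frame \cite{DR18}. Christoffersen and Dutkay \cite{CD20} described the associated Cuntz representations in terms of random walks on finite graphs. Some restriction on $B$ is needed: the middle third Cantor measure has no Fourier frame at all \cite{DLT26}.

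We replace the numbers in \eqref{eqscalar} by projections on a second Hilbert space:
\begin{equation}\label{eqop}
\sum_l v_A(l/N)v_A(l/N)^*\otimes Q_l=I.
\end{equation}
Every spectrum of a product $\mu(N,A)\times\mu'$ gives an identity of this type. Conversely, \eqref{eqop} leads to a spectrum if the $Q_l$ act on $L^2(\mu')$ and are spanned by exponentials in a suitable way. We will choose $A$ so that \eqref{eqop} forces the $Q_l$ to contain two commuting walks on a half-line, and a computation on the quadrant which they span. We will choose $\mu'$ so that it has room for such walks.

Several ingredients come from elsewhere. That a product may be spectral when a factor is not was shown by Somlai \cite{Som24}. Noncommutativity is forced by the Mermin--Peres square \cite{Mer90,Per90}, and the use of operator solutions of finite constraint systems to encode computation follows Slofstra \cite{Slo20}. Proposition \ref{prcells} is the equi-positivity argument of \cite{DHL19,AFL19}. Proposition \ref{prtiling} is a form of Fuglede's local translations \cite{Fug74}; see also \cite[Lemma 3.1]{CLZ26}. Lemma \ref{lemstack} adapts to projections the stacking of tiles used by Greenfeld and Tao \cite{GT24}. We prove all of these in the form in which we use them.

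\section{General results}

Let $\mu=\mu(N,B_1)\times\dots\times\mu(N,B_r)=\mu(N,B_1\times\dots\times B_r)$ be a measure on $\br^d$. We call the factors {\it channels}. For $n\in\bn^r$, where $0\in\bn$, let $N^n$ multiply the coordinates of channel $c$ by $N^{n_c}$, and let $T^n$ delete the first $n_c$ digits in channel $c$. We write $\hat\mu(t)=\int e_t\,d\mu$.

\begin{definition}\label{decell}
For $\lambda\in\bz^d$ and $n\in\bn^r$, let $S_{\lambda,n}f=e_\lambda\cdot(f\circ T^n)$. The range $C(\lambda,n)$ of this isometry is a {\it cell} of {\it depth} $n$. A projection is {\it cellular} if its range is an orthogonal sum of finitely or countably many cells. The zero projection is cellular.
\end{definition}

We have $e_\lambda=g\cdot(e_{N^{-n}\lambda}\circ T^n)$, where $g$ is a unimodular function of the deleted digits, and $C(\lambda,n)=\{g\cdot(f\circ T^n):f\in L^2(\mu)\}$. Thus the cell depends only on $\lambda$ modulo $N^n\bz^d$. If $f$ is a function of the deleted digits and $P_C$ is the projection onto $C=C(\lambda,n)$, then
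\begin{equation}\label{eqcell}
|\ip{f}{e_\lambda}|=|\hat\mu(N^{-n}\lambda)|\,\|P_Cf\|.
\end{equation}
Also $S_{\lambda,n}S_{\lambda',n'}=S_{\lambda+N^n\lambda',\,n+n'}$. So cellular projections are preserved by conjugation with $S_{\lambda,n}$, as well as by orthogonal sums and by tensor products over different channels.

\begin{proposition}\label{prcells}
Let $C_j=C(\lambda_j,n_j)$, $j\geq1$, be finitely or countably many cells, of positive depth in every channel. Suppose that $\sum_jw_jP_{C_j}=I$ strongly, with $w_j>0$ and $w_1=1$. Then there are $\delta>0$ and a family of frequencies $\lambda\in\bz^d$, with weights $w(\lambda)$, such that
\begin{equation}\label{eqframe}
\delta^2\|f\|^2\leq\sum_\lambda w(\lambda)|\ip{f}{e_\lambda}|^2\leq\|f\|^2,\qquad(f\in L^2(\mu)).
\end{equation}
The family can be computed from a list of the $(\lambda_j,n_j,w_j)$. If all $w_j=1$, it is a spectrum.
\end{proposition}

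\begin{proof}
The support of $\mu$ embeds in the torus, so the integer exponentials are total in $L^2(\mu)$. Hence, for each $t\in\br^d$, some $\hat\mu(t+k)$, $k\in\bz^d$, is non-zero. By compactness there is a rational $0<\delta<1$ such that $|\hat\mu(t+k)|>\delta$ for some $k$, whatever $t$ is. Therefore every cell of depth $n$ can be written as $C(\lambda,n)$ with $|\hat\mu(N^{-n}\lambda)|>\delta$. We call such a $\lambda$ a {\it marker} of the cell. A marker can be found by a search.

Conjugating by $e_{\lambda_1}$, we may assume that $\lambda_1=0$. Start with the cell $C(0,0)=L^2(\mu)$, with weight $1$ and marker $0$. At each stage, replace every cell $C(\lambda,n)$, of weight $w$ and marker $\lambda$, by the cells $C(\lambda+N^n\lambda_j,n+n_j)$, with weights $ww_j$. The first of these keeps the marker $\lambda$. This is allowed because the infinite product for $\hat\mu$ shows that $|\hat\mu(N^{-n}\lambda)|$ increases with $n$. Choose any markers for the other cells.

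At stage $k$, the weighted sum of the projections onto the cells is $I$, and all depths are at least $k$. The weighted families of markers increase with $k$; take their union. The upper bound in \eqref{eqframe} holds because each $e_\lambda$ lies in its cell. By \eqref{eqcell}, the lower bound holds for functions of finitely many digits, and then for all $f$ by continuity. If all $w_j=1$, the cells of each stage are mutually orthogonal. So the family is orthonormal, and it is complete by \eqref{eqframe}.
\end{proof}

\begin{definition}
A {\it tiling} by a finite set $A\subset\bz^n$ is a pair $(U,P)$, where $U$ is a unitary representation of $\bz^n$ on a non-zero Hilbert space and $P$ is a projection, such that
$$\sum_{a\in A}U^aPU^{-a}=I.$$
\end{definition}

The terms of this sum are mutually orthogonal, as they are in any sum of projections which equals $I$. The condition is unchanged when $A$ is translated.

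\begin{proposition}\label{prtiling}
Let $\Lambda$ be a spectrum of $\mu=\mu(N,A)\times\mu(N,B')$, and let $\lambda_A$ denote the component of $\lambda$ in the first factor. Define $U^ge_\lambda=e(-g\cdot\lambda_A/N)e_\lambda$ for $\lambda\in\Lambda$. Let $P$ be the multiplication by the indicator of the set where the first digit of the first factor is a fixed $a_0\in A$. Then $(U,P)$ is a tiling by $A$. An oracle which computes $\Lambda$ computes the action of $P$ and of the $U^g$ on $L^2(\mu)$.
\end{proposition}

\begin{proof}
Let $P_a$ be the multiplication operator associated to the first digit $a$. For $\lambda,\kappa\in\Lambda$,
$$\ip{P_ae_\lambda}{e_\kappa}=e\big((a-a_0)\cdot(\lambda_A-\kappa_A)/N\big)\ip{Pe_\lambda}{e_\kappa}.$$
Hence $P_a=U^{a-a_0}PU^{a_0-a}$, and $\sum_aP_a=I$ gives the first assertion.

For the second, represent vectors by approximations with functions of finitely many digits. Then inner products, exponentials and $P$ are computable. To compute $U^gf$, compute the coefficients $\ip{f}{e_\lambda}$, in the order in which $\Lambda$ is listed, until Parseval's identity shows that the remainder is as small as required.
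\end{proof}

The next lemma combines several digit sets into one.

\begin{lemma}\label{lemstack}
Given finite sets $A_1,\dots,A_r\subset\bz^n$ of the same cardinality, one can compute an integer $J$ and a map $\kappa:\{0,\dots,J-1\}\to\{1,\dots,r\}$ such that $A=\bigcup_{k<J}A_{\kappa(k)}\times\{k\}$ has the following properties.
\begin{enumerate}
\item[(i)] If $(U,P)$ is a tiling by $A$, then $\tilde P=\sum_{k<J}U^{(0,k)}PU^{-(0,k)}$ is a projection, and $(U|_{\bz^n},\tilde P)$ is a tiling by every $A_i$.
\item[(ii)] For $j\in\bz$, we have $m_A(\xi,j/J)=0$ if all $m_{A_i}(\xi)=0$, and also if $\xi=0$ and $J\nmid j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose $\kappa$ so that every colour $i$ occurs in $[J/3,2J/3)$ and, for all colours $i,i'$ and all $0<|h|<2J/3$, there is a $k$ with $\kappa(k)=i$ and $\kappa(k+h)=i'$. For each such $h$ there are at least $J/6$ disjoint pairs $\{k,k+h\}$. So a random colouring works when $J$ is large, and $\kappa$ can be found by a search. Part (ii) is clear.

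For (i), let $X_{i,h}=\sum_{a\in A_i}U^{(a,h)}PU^{-(a,h)}$. These are projections, and
\begin{equation}\label{eqstack}
\sum_{k<J}X_{\kappa(k),k+h}=I,\qquad(h\in\bz).
\end{equation}
By the choice of $\kappa$, we get $X_{i,0}X_{i',h}=0$ for $0<|h|<2J/3$. Given $j$, take $k_0\in[J/3,2J/3)$ with $\kappa(k_0)=j$, and multiply \eqref{eqstack}, with $h=-k_0$, by $X_{i,0}$. This gives $X_{i,0}=X_{i,0}X_{j,0}$. Since $i$ and $j$ are arbitrary, $X_{i,0}$ does not depend on $i$, and neither does its conjugate $X_{i,h}$. Now \eqref{eqstack} reads $\sum_{k<J}X_{i,k}=I$ for every $i$, which is (i).
\end{proof}

\section{The constraint system associated to a Turing machine}

\begin{definition}
A {\it constraint system} is a finite graph, with a finite set of {\it outcomes} for each vertex, and a set of {\it allowed} pairs of outcomes for each edge. A {\it solution} consists of projections $[v=a]$ on a non-zero Hilbert space, one for each vertex $v$ and outcome $a$, such that $\sum_a[v=a]=I$ for all $v$ and, for every edge $\{v,v'\}$, the projections $[v=a]$ and $[v'=a']$ commute, with product zero unless $(a,a')$ is allowed.

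A vector {\it has} $v=a$ if it is in the range of $[v=a]$. When the outcomes are numbers, we also write $v$ for the operator $\sum_aa[v=a]$.
\end{definition}

\begin{definition}
A {\it switch} is the following system, with $15$ vertices and $18$ edges. Nine vertices $M_{ij}$, $1\leq i,j\leq 3$, have outcomes $0,\pm1$. The other six are the {\it lines}, that is, the rows and columns of the array $(M_{ij})$. The outcomes of a line are $(0,0,0)$ and the triples of signs with product $1$, except that the product is $-1$ for the third column. Each line is joined to its three entries, which must agree with it. We put $X=M_{12}$ and $Z=M_{21}$.
\end{definition}

In a solution, the projections $M_{ij}^2$ agree along every line, so they are all equal. On their range, the third row and the third column give
$$(M_{11}Z)(XM_{22})=M_{33}=-(M_{11}X)(ZM_{22}).$$
Therefore
\begin{equation}\label{eqanti}
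X^2=Z^2,\qquad XZ=-ZX.
\end{equation}
So $X$ maps the range of $[Z=\pm1]$ isometrically onto that of $[Z=\mp1]$.

Now fix a Turing machine $M$. We use the usual simulation of $M$ by a cellular automaton of radius one. It has a finite alphabet $\Delta$ containing $0,1,\#,\bot$, and a rule $\varphi:\Delta^3\to\Delta$ with $\varphi(\#,\#,\#)=\#$. It starts from the configuration $\dots\#\#\omega_0\omega_1\dots$. In its first step it replaces the bits by tape symbols and puts the head on the first of them. It then follows $M$, and writes $\bot$ exactly when $M$ halts. Shifting the configuration one place to the right at each step, we obtain an array with
$$y_{i,0}=\omega_i\ \ (i\geq0),\qquad y_{i,j}=\#\ \ (i<0),\qquad y_{i,j+1}=\varphi(y_{i-2,j},y_{i-1,j},y_{i,j}).$$

A {\it tile} is a triple $t=(a,b,c)\in\Delta^3$ with $\varphi(t)\neq\bot$. Its west, south, east and north colours are $(a,b)$, $c$, $(b,c)$ and $\varphi(t)$. A tile is determined by its west and south colours. We have $\omega\in\mathcal P_M$ if and only if all the triples
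$$t_{i,j}(\omega)=(y_{i-2,j},y_{i-1,j},y_{i,j}),\qquad(i,j\geq0),$$
are tiles.

\begin{definition}\label{desystem}
The system $\mathcal S_M$ has eight switches, with distinguished vertices $X_g,Z_g$ and $X_g',Z_g'$, $1\leq g\leq4$. It also has a vertex $W$ with outcomes $0,1$, six vertices $F_g,F'_g$, $2\leq g\leq4$, and a vertex $C$. The outcomes of $C$ are the tuples $(z_1,\dots,z_4,z'_1,\dots,z'_4,w,t)$, where $z_g,z_g'\in\{0,\pm1\}$, $w\in\{0,1\}$ and $t$ is a tile, such that:
\begin{enumerate}
\item[(a)] $z_1,z_2,z_1',z_2'$ are non-zero;
\item[(b)] if $z_2=1$, then $z_3=1$ or $z_4=1$, and likewise with primes;
\item[(c)] if $z_1=1$, the west colour of $t$ is $(\#,\#)$; if $z_1'=1$, its south colour is $w$.
\end{enumerate}
Besides the edges of the switches, there are two kinds of edges.

First, $C$ is joined to $Z_g,Z'_g,W,F_g,F_g'$, whose outcomes must be the following functions of its own. We require $Z_g=z_g$, $Z'_g=z'_g$, $W=w$ and $F_2=F_2'=t$. For $g=3,4$, the outcome of $F_g$ is the east colour of $t$ if $z_g=1$, the west colour if $z_g=-1$, and a symbol $*$ if $z_g=0$. The same holds for $F_g'$, with $z'_g$ and the north and south colours.

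Second, there are edges on which all pairs are allowed, so that they only impose commutation. They join $X_g$ to $F_g$ and $X_g'$ to $F_g'$ for $2\leq g\leq4$, and each of the nine vertices $X_g,Z_g,W$ to each of the eight vertices $X'_{g'},Z'_{g'}$.
\end{definition}

The graph does not depend on $M$. It has $128$ vertices and $144+15+6+72=237$ edges, and all degrees lie between $2$ and $15$.

\begin{proposition}\label{prsound}
Suppose that $\mathcal S_M$ has a solution. Any oracle which computes a non-zero vector, and the action of the projections of the solution, computes a point of $\mathcal P_M$.
\end{proposition}

\begin{proof}
By (a) and \eqref{eqanti}, applying spectral projections of $Z_1,Z_1'$ and, if necessary, $X_1$ and $X_1'$, we obtain a vector $\psi\neq0$ which has $Z_1=Z_1'=1$.

A {\it horizontal step} with bit $w$ is one of the operators
$$H=[W=w]\,X_g\,[Z_g=1]\,X_2^{\epsilon}\,[Z_2=(-1)^\epsilon],\qquad g\in\{3,4\},\ \epsilon\in\{0,1\}.$$
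A {\it vertical step} is defined in the same way with primes, and without the first factor. Horizontal and vertical steps commute.

No non-zero vector is annihilated by all horizontal steps. Indeed, for some $\epsilon$ the last two factors turn it into a non-zero vector with $Z_2=1$. By (b), some $[Z_g=1]$ does not annihilate this vector, and $X_g$ is isometric on the result. The same is true for vertical steps.

If a vector has tile $t$, its image under a horizontal step has a definite west colour, namely the east colour of $t$. Indeed, the last three factors preserve the tile, so the vector to which $X_g$ is applied has $Z_g=1$ and $F_g$ equal to the east colour of $t$. The operator $X_g$ preserves $F_g$ and changes $Z_g$ to $-1$, and $[W=w]$ commutes with the tile. In the same way, a vertical step turns the north colour into the south colour.

Choose $H_0=[W=\omega_0]$, and then horizontal steps $H_1,H_2,\dots$, with bits $\omega_1,\omega_2,\dots$, so that $H_i\cdots H_0\psi\neq0$ for all $i$. The oracle can make these choices, since the non-vanishing of a vector is confirmed by a finite computation. We claim that $\omega\in\mathcal P_M$.

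Fix $n$. There are vertical steps $V_1,\dots,V_n$ such that the vectors
$$\psi_{i,j}=H_i\cdots H_0V_j\cdots V_1\psi,\qquad(0\leq i,j\leq n),$$
are non-zero for $i=j=n$, and hence for all $i,j$. The vector $\psi_{0,j}$ has $Z_1=1$, so it has west colour $(\#,\#)$. The vector $\psi_{i,0}$ has $Z_1'=1$ and $W=\omega_i$, so it has south colour $\omega_i$. Moreover $\psi_{i,j}=H_i\psi_{i-1,j}$ for $i\geq1$, and $\psi_{i,j}=V_j\psi_{i,j-1}$ for $j\geq1$. By induction on $i+j$, the vector $\psi_{i,j}$ has the west and south colours of $t_{i,j}(\omega)$. Since it is non-zero, $t_{i,j}(\omega)$ is a tile, and $\psi_{i,j}$ has this tile. This proves the claim.
\end{proof}

\section{An explicit solution associated to a walk on the half-line}

Let $N\geq40$ be even, let $B_0$ be the standard basis of $\bz^{16}$, and put $\nu=\mu(N,B_0)$. A {\it sign vector} is a vector in $\bc^{16}$ with all entries $\pm1/4$. The sign vectors are the $v_{B_0}(l/N)$ with $l\in\{0,N/2\}^{16}$. So the tensor product of a sign vector with $L^2(\nu)$ is a cell.

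With the Pauli matrices $\sigma_x,\sigma_z$, define on $\bc^{16}=(\bc^2)^{\otimes4}$
\begin{align*}
\mathsf X&=\sigma_x\otimes1\otimes1\otimes1,&\mathsf Z&=\sigma_z\otimes\sigma_x\otimes1\otimes1,\\
\tilde{\mathsf X}&=1\otimes1\otimes\sigma_x\otimes1,&\tilde{\mathsf Z}&=1\otimes1\otimes\sigma_z\otimes\sigma_x,
\end{align*}
and
\begin{equation}\label{eqsquare}
(\mathsf M_{ij})=\begin{pmatrix}
\tilde{\mathsf X}&\mathsf X&\mathsf X\tilde{\mathsf X}\\
\mathsf Z&\tilde{\mathsf Z}&\mathsf Z\tilde{\mathsf Z}\\
\mathsf Z\tilde{\mathsf X}&\mathsf X\tilde{\mathsf Z}&\mathsf Z\mathsf X\tilde{\mathsf X}\tilde{\mathsf Z}
\end{pmatrix}.
\end{equation}
These self-adjoint involutions commute along each line and solve the switch.

\begin{lemma}\label{lemsign}
Each joint eigenspace of a line of \eqref{eqsquare} has an orthonormal basis of sign vectors.
\end{lemma}

\begin{proof}
The first two entries $g,h$ of the line are signed permutation matrices, whose permutations are two independent translations of $\bff_2^4$. On each of the four cosets of the group of these translations, the eigenspace has a vector $(1\pm g)(1\pm h)\delta_a$ with entries $\pm1$. These four vectors form a basis of the eigenspace. Combine them with a real Hadamard matrix of order four.
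\end{proof}

By the lemma, we can fix sets $L_1,L_0\subset\{0,N/2\}^{16}$ whose sign vectors are orthonormal bases of the eigenspaces $\mathsf Z=1$ and $\mathsf Z=-1$, respectively. The isometries $S_l$, $l\in L_0\cup L_1$, form a representation of the Cuntz algebra $\mathcal O_{16}$ on $L^2(\nu)$. For a binary word $\beta=\beta_1\dots\beta_n$ and a $16\times16$ matrix $O$, put
$$O^\beta=\sum_{l_i\in L_{\beta_i}}S_{l_1}\cdots S_{l_n}(O\otimes I)S_{l_n}^*\cdots S_{l_1}^*,\qquad E_\beta=I^\beta.$$
The map $O\mapsto O^\beta$ is a $*$-homomorphism, and it sends the projection onto a sign vector to a cellular projection. Also
$$E_\beta=E_{\beta1}+E_{\beta0},\qquad \mathsf Z^\beta=E_{\beta1}-E_{\beta0}.$$

\begin{lemma}\label{lemdecay}
The projections $E_{0^n}$ converge strongly to $0$.
\end{lemma}

\begin{proof}
Let $\Pi=(1-\mathsf Z)/2$. Since $\ip{\mathsf Zv_{B_0}(0)}{v_{B_0}(0)}=0$, we have, for $\|t\|_\infty\leq1$,
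$$\|\Pi v_{B_0}(t/N)\|\leq 1/\sqrt2+2\pi/N<0.9.$$
The maps $t\mapsto(t-l)/N$ preserve the cube $\|t\|_\infty\leq 1$. By \eqref{eqwalk} and induction, $\|E_{0^n}e_t\|\leq0.9^n$ on this cube. These exponentials are total in $L^2(\nu)$, by analyticity of the Fourier transform.
\end{proof}

We now use two channels, and write the letters of a word in them alternately. For a binary word $\gamma=\gamma_0\gamma_1\dots$, let
$$R(\gamma)=E_{\gamma_0\gamma_2\dots}\otimes E_{\gamma_1\gamma_3\dots},\qquad\text{on }L^2(\nu\times\nu).$$
Then $R(\gamma)=R(\gamma0)+R(\gamma1)$, so Lemma \ref{lemdecay} gives
\begin{equation}\label{eqhalf}
\sum_{i\geq0}R(0^i1)=I.
\end{equation}
The projection $R(0^i1)$ will be the point $i$ of a half-line.

The reason for using two channels is that each of the last two letters of a word is the last letter in its own channel. Call $(\gamma^+,\gamma^-)$ a {\it pair} if the two words differ in exactly one letter, this letter is one of the last two, and it equals $1$ in $\gamma^+$. Let $\beta$ be the word formed by the earlier letters in its channel, and let $\beta'$ be the word in the other channel. Then $\rho(O)=O^\beta\otimes E_{\beta'}$, with the factors in the order of the channels, is a $*$-homomorphism with
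$$\rho(I)=R(\gamma^+)+R(\gamma^-),\qquad\rho(\mathsf Z)=R(\gamma^+)-R(\gamma^-).$$
By Lemma \ref{lemsign}, $\rho$ sends the joint spectral projections of each line to cellular projections.

\begin{proposition}\label{prsolution}
For each $\omega\in\mathcal P_M$, the system $\mathcal S_M$ has a solution on $L^2(\nu^4)$ in which all the projections $[v=a]$, and their products along edges, are cellular. Their decompositions into cells can be listed with the oracle $\omega$.
\end{proposition}

\begin{proof}
Consider the following four families of pairs.
$$\begin{array}{lll}
g=1:&(1,\ 0);&\\
g=2:&(0^i11,\ 0^i10),&i\geq0;\\
g=3:&(0^i11,\ 0^i01),&i\text{ even};\\
g=4:&(0^i11,\ 0^i01),&i\text{ odd}.
\end{array}$$
The second family exchanges the two halves of each point of the half-line. The last two families move one half of the point $i$ onto the whole of the point $i+1$.

In each family, the projections $\rho(I)$ are mutually orthogonal. By \eqref{eqhalf}, their sum is $I$ for $g=1,2$, and for $g=3,4$ its complement is a sum of projections $R(0^i1a)$. For switch number $g$, put $M_{kl}=\sum\rho(\mathsf M_{kl})$, where the sum is over family $g$, and give to the lines their joint spectral projections. This is a cellular solution of the switch. We let the unprimed switches act on the first two channels and the primed ones on the last two.

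The projections $R(0^i1a)\otimes R(0^j1b)$, with $i,j\geq0$ and $a,b\in\{0,1\}$, are cellular and sum to $I$. All the $Z_g,Z_g'$ are scalar on each of them. On this subspace, let $C$ have these scalars as its entries $z_g,z_g'$, together with $w=\omega_i$ and $t=t_{i,j}(\omega)$. Condition (a) holds. Condition (b) holds because $z_2=1$ means $a=1$. Condition (c) holds because $z_1=1$ means $i=0$ and $z_1'=1$ means $j=0$. Define $W,F_g,F_g'$ as the prescribed functions of $C$. This takes care of the edges at $C$.

The operators $X_g,Z_g,W$ act on the first two channels, and $X_g',Z_g'$ on the last two. So they commute, and the products of their spectral projections are cellular.

Finally, let $\rho$ come from a pair in family $g\geq2$. Then $F_g$ is constant on the range of $\rho(I)\otimes R(0^j1)$. For $g=2$ its value is $t_{i,j}(\omega)$. For $g=3,4$ it is the east colour of $t_{i,j}(\omega)$, which is the west colour of $t_{i+1,j}(\omega)$. On the complement of these subspaces, $X_g=0$ and $F_g=*$. Hence $X_g$ commutes with $F_g$. Their joint spectral projections, other than $[X_g=0]$, are sums of the cellular projections $\rho((1\pm\mathsf X)/2)\otimes R(0^j1)$. The same argument applies to $X_g'$ and $F_g'$.

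Each term in these decompositions is determined by finitely many entries of $\omega$, which gives the last assertion.
\end{proof}

\section{The digit set associated to a constraint system}

In this section we turn $\mathcal S_M$ into an identity of the form \eqref{eqop}, and then prove the main theorem.

\begin{theorem}\label{thdigits}
From $\mathcal S_M$ one can compute a finite set $A\subset\bn^{5122}$ and an even integer $N_0$ with the following properties.
\begin{enumerate}
\item[(i)] For every solution of $\mathcal S_M$ there is a finite sum
$$\sum_\alpha v_A(\xi_\alpha)v_A(\xi_\alpha)^*\otimes Q_\alpha=I,\qquad N_0\xi_\alpha\in\bz^{5122},$$
in which each $Q_\alpha$ is $I$, a projection $[v=a]$, or a product of two such projections along an edge. At least one $Q_\alpha$ is $I$.
\item[(ii)] Let $(U,P)$ be a tiling by $A$, and let $f\neq 0$ be a vector fixed by $U$. Then $\mathcal S_M$ has a solution on a subspace $K_0$. Its projections are restrictions of polynomials in $P$ and the $U^g$, with algebraic coefficients, and some such polynomial maps $f$ to a non-zero vector of $K_0$.
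\end{enumerate}
\end{theorem}

The outcome sets of $\mathcal S_M$ grow with $M$. To keep the dimension fixed, we record an outcome as the order of a point of the circle. Choose a set $\Omega$ of odd primes with a surjection onto every outcome set. We replace each outcome set by $\Omega$, and allow a pair of primes when the corresponding pair of outcomes is allowed. Solutions of the new system give solutions of the old one by summation. Conversely, we may use one prime for each outcome and give the zero projection to the others. Let $q=\prod_{p\in\Omega}p$.

\begin{definition}
A {\it node} is a pair $h=(v,i)$, where $v$ is a vertex and $i\in\{1,2\}$. The nodes $(v,1)$ and $(v,2)$ are {\it twins}. Two nodes are {\it linked} if they are twins or if their vertices are adjacent. There are $256$ nodes and $1076$ linked pairs.

Let $\Sigma$ be a set of $2^{12}$ {\it sites}. We give each linked pair a site of its own, and each node five private sites. The remaining sites are {\it blank}. Let $T_h$ consist of the private sites of $h$ and the sites of the pairs which contain $h$. Let $\hat T_h$ consist of four of the private sites. The sets $T_h$, $\hat T_h$ and $T_h\setminus\hat T_h$ have even cardinalities between $4$ and $36$. If $h$ and $h'$ are linked, then $|T_h\cap T_{h'}|=1$.

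Let $\Gamma$ be the finite subgroup of $(\br/\bz)^{5121}$ with coordinates
$$u_s\in\tfrac12\bz/\bz\ \ (s\in\Sigma),\qquad \eta,\,Y_h,\,\hat Y_h\in\tfrac1q\bz/\bz,\qquad D_h,\,\hat D_h\in\tfrac12\bz/\bz.$$
We identify $\bz^{5121}$ with the integer linear forms in these coordinates, and put $u(T)=\sum_{s\in T}u_s$.
\end{definition}

\begin{definition}
For a bijection $\sigma:\Sigma\to\bff_2^{12}$, let $\sigma_k=u(\{s:\sigma(s)_k=1\})$. Let $\varepsilon_1,\varepsilon_2$ be the first two basis vectors of $\bff_2^{12}$. A {\it key} is a tuple of forms $\pi=(\pi_0,\pi_1,\dots,\pi_{12})$ of one of the following types.
\begin{enumerate}
\item[(K1)] $(\eta,\sigma_1,\sigma_2,\dots,\sigma_{12})$, for any $\sigma$.
\item[(K2)] $(\eta,\sigma_1+F,\sigma_2,\dots,\sigma_{12})$, where $\sigma(T)+\varepsilon_1=\sigma(T)$ and $(F,T)$ is one of
\begin{equation}\label{eqforms}
(G_h,T_h),\quad(\hat G_h,\hat T_h),\quad(G_h-\hat G_h,T_h\setminus\hat T_h),\qquad G\in\{Y,D\}.
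\end{equation}
\item[(K3)] $(\eta,\sigma_1+F,\sigma_2+F',\sigma_3,\dots,\sigma_{12})$, where $h,h'$ are linked, $\sigma(T_h)+\varepsilon_1=\sigma(T_h)$ and $\sigma(T_{h'})+\varepsilon_2=\sigma(T_{h'})$. For twins,
$$(F,F')=\big(D_h+u(T_h),\ D_{h'}+u(T_{h'})\big).$$
Otherwise $(F,F')=\big(\frac qpY_h,\frac q{p'}Y_{h'}\big)$, where $(p,p')$ is any pair which is not allowed on the corresponding edge.
\item[(K4)] $(\eta+Y_h,\sigma_1+D_h,\sigma_2,\dots,\sigma_{12})$, for any $h$ and any $\sigma$.
\end{enumerate}
The key {\it separates} $\xi,\xi'\in\Gamma$ if $\pi_0(\xi-\xi')\neq0$, or $\pi_k(\xi-\xi')=\frac12$ for some $k\geq1$.
\end{definition}

The forms in a key are linearly independent. Hence the set
$$A_\pi=\Big\{j\pi_0+\sum_{k=1}^{12}\epsilon_k\pi_k:\ 0\leq j<q,\ \epsilon_k\in\{0,1\}\Big\}$$
has $2^{12}q$ elements. The function $m_{A_\pi}$ is a product of thirteen geometric sums, and for $\xi,\xi'\in\Gamma$,
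\begin{equation}\label{eqsep}
m_{A_\pi}(\xi-\xi')=0\quad\Longleftrightarrow\quad\pi\text{ separates }\xi\text{ and }\xi'.
\end{equation}

Let $\Gamma^\perp\subset\bz^{5121}$ be the annihilator of $\Gamma$. Fix one key $\pi$. For each $g$ in a basis of $\Gamma^\perp$, form a set $A_g$ by replacing one element $a$ of $A_\pi$ by $a+g$, where $a$ is chosen so that $a+g\notin A_\pi$. Then $m_{A_g}=m_{A_\pi}$ on $\Gamma$. Translate all the sets $A_\pi$ and $A_g$ into $\bn^{5121}$, and apply Lemma \ref{lemstack} to them. This defines $A$ and $J$. We put $N_0=2qJ$.

\begin{proof}[Proof of Theorem \ref{thdigits}(i)]
There is a map $c=(c_1,c_2):\frac1q\bz/\bz\to\{0,\frac12\}^2$ such that
\begin{equation}\label{eqcolour}
c(\eta+1/p)\neq c(\eta),\qquad(p\in\Omega,\ \eta\in\tfrac1q\bz/\bz).
\end{equation}
Indeed, write the group as the direct sum of the cycles $\frac1p\bz/\bz$, colour each cycle properly with the elements of $\bz/3\bz$, and add the colours.

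Suppose that a prime $p_v$ is assigned to each vertex $v$. For $s\in\Sigma$ and $\eta\in\frac1q\bz/\bz$, define a point $\xi(s,\eta)\in\Gamma$ as follows. It has the given coordinate $\eta$, it has $u_s=\frac12$, and its other $u$-coordinates are zero. For $h=(v,i)$, put $d_h=c_i(\eta+1/p_v)-c_i(\eta)$ and
\begin{align*}
Y_h&=1_{T_h}(s)/p_v,& D_h&=c_i(\eta)+d_h1_{T_h}(s)=c_i(\eta+Y_h),\\
\hat Y_h&=1_{\hat T_h}(s)/p_v,&\hat D_h&=d_h1_{\hat T_h}(s).
\end{align*}

A key involves at most two vertices. We claim that it separates $\xi(s,\eta)$ and $\xi(s',\eta')$ whenever $(s,\eta)\neq(s',\eta')$, provided that, if it involves two adjacent vertices, their primes form an allowed pair.

Consider first (K4). If the values of $\eta+Y_h$ differ, the points are separated. If they agree, then the values of $D_h$ agree and $s\neq s'$, so some $\pi_k$ separates the points. For the other keys we may assume that $\eta=\eta'$ and $s\neq s'$. The case (K1) is clear. For (K2), either $\sigma(s)$ and $\sigma(s')$ differ in a coordinate $k\geq2$, or they differ by $\varepsilon_1$. In the second case $s,s'$ are both in $T$ or both outside $T$, so $F$ has the same value at the two points and $\pi_1$ separates them. For (K3), the forms $F$ and $F'$ depend on $s$ only through $1_{T_h}(s)$ and $1_{T_{h'}}(s)$, respectively, and one of them does not depend on $s$ at all. For twins this holds because $d_h=\frac12$ or $d_{h'}=\frac12$, by \eqref{eqcolour}. Otherwise it holds because $q/(pp_v)$ is an integer unless $p_v=p$. So the argument for (K2) applies, and the claim is proved.

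Now take a solution. The point $\xi(s,\eta)$ depends only on the primes at the vertices $v$ for which $s$ belongs to some $T_{(v,i)}$. There are no such vertices, or one, or two adjacent ones. For an assignment $\tau$ of primes to them, write $\xi(s,\eta,\tau)$ for the point, and $Q_{s,\tau}$ for the product of the projections $[v=\tau_v]$. For each $s$, we have $\sum_\tau Q_{s,\tau}=I$. For $\alpha=(s,\eta,\tau,j)$, $0\leq j<J$, put
$$\xi_\alpha=\big(\xi(s,\eta,\tau),\,j/J\big),\qquad Q_\alpha=Q_{s,\tau}.$$

Suppose that $\alpha\neq\alpha'$ and $Q_\alpha Q_{\alpha'}\neq0$. If $(s,\eta)=(s',\eta')$, then $\tau=\tau'$ and $j\neq j'$. Otherwise, consider any key. The projections at the vertices which it involves commute with each other. Since $Q_{s,\tau}Q_{s',\tau'}\neq0$, the restrictions of $\tau$ and $\tau'$ to these vertices have a common allowed extension. By the claim, the key separates the two points. In both cases, \eqref{eqsep} and Lemma \ref{lemstack}(ii) show that $v_A(\xi_\alpha)\perp v_A(\xi_{\alpha'})$.

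Thus the sum in (i) is a projection. Its partial trace over $\ell^2(A)$ is $\sum_\alpha Q_\alpha=2^{12}qJ\cdot I=|A|\,I$. The complementary projection has partial trace zero, so it is zero. Finally, $Q_\alpha=I$ at the blank sites.
\end{proof}

For the converse, we must first recover the sites. Let $\mathcal W$ be the group of subsets of $\Sigma$, under symmetric difference, modulo complements. Call $w,w'\in\mathcal W$ {\it neighbours} if $w+w'$ is represented by a set of two elements. Each bijection $\sigma:\Sigma\to\bff_2^{12}$ extends to a homomorphism $\sigma(w)=\sum_{s\in w}\sigma(s)$ on $\mathcal W$.

\begin{lemma}\label{lemsimplex}
Let $(\bar Q_w)_{w\in\mathcal W}$ be projections such that
\begin{equation}\label{eqfibres}
\sum_{\sigma(w)=z}\bar Q_w=I\qquad\text{for all }\sigma\text{ and all }z\in\bff_2^{12}.
\end{equation}
Then the $\bar Q_w$ commute. For each non-zero joint eigenspace $K_0$ there is a $w_*\in\mathcal W$ such that the projections which equal $I$ on $K_0$ are those with indices $w_s=w_*+\{s\}$, $s\in\Sigma$. The product of any three of the $\bar Q_{w_s}$ is the projection onto $K_0$.
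\end{lemma}

\begin{proof}
The group $\bff_2^{12}$ has subsets with sum zero of every cardinality other than $2$ and $2^{12}-2$. To see this, take such subsets of cardinalities $0,1,3,6$ in a subspace of dimension four, add affine planes outside this subspace, and take complements. So, if $w\neq w'$ are not neighbours, then $\sigma(w)=\sigma(w')$ for some $\sigma$, and $\bar Q_w\bar Q_{w'}=0$.

Let $w'=w+\{i,j\}$ and $w''=w+\{k,l\}$, with $i,j,k,l$ distinct. Choose $\sigma$ with $\sigma(\{i,j,k,l\})\neq0$. The elements which are equal to, or neighbours of, each of $w'$ and $w''$ differ from $w$ by even subsets of $\{i,j,k,l\}$. Among them, only $w$ has the value $\sigma(w)$. Inserting \eqref{eqfibres}, with $z=\sigma(w)$, in the product $\bar Q_{w''}\bar Q_{w'}=0$, we get
\begin{equation}\label{eqthree}
\bar Q_{w''}\bar Q_w\bar Q_{w'}=0.
\end{equation}
Now multiply $\bar Q_w\bar Q_{w'}$ on the left by \eqref{eqfibres}, with $z=\sigma(w')$. The neighbours of $w$ with this value, other than $w'$, are of the form $w''$ above. By \eqref{eqthree}, $\bar Q_w\bar Q_{w'}=\bar Q_{w'}\bar Q_w\bar Q_{w'}$. This operator is self-adjoint, so the two projections commute.

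On $K_0$, exactly $2^{12}$ of the projections equal $I$, and their indices are pairwise neighbours. After translating one index to $0$, the others are $2^{12}-1$ pairwise intersecting sets of two elements. So they are all the two-element sets through one point. This gives the description of the indices, and shows that any three of them determine the rest. The last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thdigits}(ii)]
By Lemma \ref{lemstack}(i), $\tilde P$ gives a tiling by all the sets $A_\pi$ and $A_g$. Subtracting the identities for $A_g$ and for the set from which it was formed, we see that $U^g$ commutes with $\tilde P$ for all $g\in\Gamma^\perp$. Restrict to the closed subspace generated by $f$ under $\tilde P$ and $U|_{\bz^{5121}}$. On this subspace $\Gamma^\perp$ acts trivially, so
$$U^g=\sum_{\xi\in\Gamma}e(g\cdot\xi)E(\xi),$$
where the projections $E(\xi)$ are polynomials in $U$. Multiplying the tiling identity for $A_\pi$ by $E(\xi)$ and $E(\xi')$, we get
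$$m_{A_\pi}(\xi-\xi')\,E(\xi)\tilde PE(\xi')=\delta_{\xi\xi'}E(\xi).$$
Let $K\neq0$ be the range of $\tilde P$. It follows that the operators $Q_\xi=2^{12}q\,\tilde PE(\xi)\tilde P$ are projections on $K$, that their sum is $2^{12}q\,I$, and that
\begin{equation}\label{eqkey}
\xi\neq\xi',\quad Q_\xi Q_{\xi'}\neq0\quad\Longrightarrow\quad\text{every key separates }\xi\text{ and }\xi'.
\end{equation}

A key of type (K1) has $2^{12}q$ fibres in $\Gamma$, and the projections in one fibre are mutually orthogonal. Comparing with the total sum, we see that each fibre sums to $I$. From now on we use only points with $\eta=0$. For $w\in\mathcal W$, let $\bar Q_w$ be the sum of the $Q_\xi$ over the points for which $\{s:u_s=\frac12\}$ represents $w$. These projections satisfy \eqref{eqfibres}. Fix $K_0$ and $(w_s)$ as in Lemma \ref{lemsimplex}. We say that $\xi$ lies {\it at the site $s$} if it occurs in the sum for $\bar Q_{w_s}$, and we abbreviate $\bar Q_s=\bar Q_{w_s}$. If $\xi,\xi'$ lie at $s,s'$, then
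$$\sigma_k(\xi-\xi')=\tfrac12\big(\sigma(s)_k+\sigma(s')_k\big),\qquad u(T)(\xi-\xi')=\tfrac12\big(1_T(s)+1_T(s')\big),$$
the second formula for every $T$ of even cardinality.

For a form $F$, let $\Pi_s(a)$ be the sum of the $Q_\xi$ over the points at $s$ with $F(\xi)=a$. We call this family of projections the {\it observable} $F$ at $s$. Observables at the same site commute, and satisfy the same linear relations as their forms.

Let $(F,T)$ be as in \eqref{eqforms}, and let $s\neq s'$ be on the same side of $T$, that is, both in $T$ or both outside it. There is a key (K2) with $\sigma(s)+\sigma(s')=\varepsilon_1$. It separates a point at $s$ from a point at $s'$ only if $F$ has the same value on them. By \eqref{eqkey},
$$\Pi_s(a)\bar Q_{s'}=\Pi_s(a)\Pi_{s'}(a)=\bar Q_s\Pi_{s'}(a).$$
The right-hand side is unchanged by left multiplication with $\bar Q_{s'}$, so $\Pi_s(a)$ commutes with $\bar Q_{s'}$. Each side of $T$ has at least three sites. By Lemma \ref{lemsimplex}, $\Pi_s(a)$ preserves $K_0$, and on $K_0$ it equals $\Pi_{s'}(a)$. Thus $F$ defines two observables on $K_0$: $F^{\ins}$ at the sites in $T$, and $F^{\out}$ at the other sites.

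Fix a node $h$, and let $G,G'\in\{Y,D\}$. The observable $(G'_h)^{\ins}$ commutes with $\hat G_h^{\out}$, since both occur at a site of $T_h\setminus\hat T_h$. It commutes with $(G_h-\hat G_h)^{\out}$, since both occur at a site of $\hat T_h$. At a blank site, the sum of the last two observables is $G_h^{\out}$. Hence $Y_h^{\ins},D_h^{\ins},Y_h^{\out},D_h^{\out}$ all commute. They also commute with the four observables of any linked node $h'$, because each of the four combinations of ``in'' and ``out'' occurs at some site. Define
$$y_h=Y_h^{\ins}-Y_h^{\out},\qquad d_h=D_h^{\ins}-D_h^{\out}.$$

Suppose that a non-zero vector of $K_0$ is a joint eigenvector of some observables at $s$ and some at $s'\neq s$. Then there are points $\xi,\xi'$ at $s,s'$, with the corresponding values, such that $Q_\xi Q_{\xi'}\neq0$. Every key separates them. We apply this to a joint eigenvector of the eight observables of two linked nodes $h,h'$, with $s\in T_h\setminus T_{h'}$ and $s'\in T_{h'}\setminus T_h$.

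A key (K4) with $\sigma(s)+\sigma(s')=\varepsilon_1$ gives
\begin{equation}\label{eqyd}
y_h=0\ \Longrightarrow\ d_h=0.
\end{equation}
Next, choose $\sigma$ which sends the common site of $T_h$ and $T_{h'}$ to $0$, the site $s$ to $\varepsilon_1$, and the site $s'$ to $\varepsilon_2$. The remaining parts of $T_h$ and $T_{h'}$ are disjoint and have even cardinalities, at most $34$. Placing them in different cosets of the span of $\varepsilon_1,\varepsilon_2$, we can satisfy the conditions in (K3). The resulting keys separate $\xi$ and $\xi'$ only if $F(\xi-\xi')=0$ or $F'(\xi-\xi')=0$. For twins this says that $d_h=\frac12$ or $d_{h'}=\frac12$. With \eqref{eqyd}, we get
\begin{equation}\label{eqnonzero}
(y_{(v,1)},y_{(v,2)})\neq(0,0).
\end{equation}
For nodes over adjacent vertices, and a pair $(p,p')$ which is not allowed, it says that
\begin{equation}\label{eqconflict}
\tfrac qp\,y_h=0\quad\text{or}\quad\tfrac q{p'}\,y_{h'}=0.
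\end{equation}

Let $[v=p]$ be the joint spectral projection of $y_{(v,1)},y_{(v,2)}$ on which $p$ is the least prime dividing the order of one of the two values. By \eqref{eqnonzero}, these projections sum to $I$ on $K_0$. They commute along edges, and by \eqref{eqconflict} their products vanish on the pairs which are not allowed. So they form a solution.

These projections, and the projection onto $K_0$, are restrictions of polynomials in $P$ and $U$ with algebraic coefficients. The images of $f$ under monomials in $\tilde P$ and $U|_{\bz^{5121}}$ are total in the subspace to which we restricted, so one of them has a non-zero projection onto $K_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain}]
Take $A$ and $N_0$ from Theorem \ref{thdigits}. Choose a multiple $N\geq40$ of $N_0$ with $A\subset\{0,\dots,N-2\}^{5122}$, and let $B=A\times B_0^4$. Then
$$\mu(N,B)=\mu(N,A)\times\nu^4$$
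is a measure in dimension $5122+64=5186$.

Suppose that an oracle computes a spectrum $\Lambda$. Subtracting one of its points, we may assume that $0\in\Lambda$. The tiling of Proposition \ref{prtiling} then fixes the constant function $1$. Theorem \ref{thdigits}(ii) gives a solution of $\mathcal S_M$ and a non-zero vector in its space. Both are specified by finitely many polynomials, so the oracle computes them. By Proposition \ref{prsound}, it computes a point of $\mathcal P_M$. This proves (i).

Let $\omega\in\mathcal P_M$. Apply Theorem \ref{thdigits}(i) to the solution of Proposition \ref{prsolution}. Every $Q_\alpha$ is cellular, and $v_A(\xi_\alpha)\otimes L^2(\mu(N,A))$ is the cell $C(N\xi_\alpha,1)$. So $L^2(\mu(N,B))$ is an orthogonal sum of cells, all of depth one in the first channel. Using the Cuntz relations once in each of the other four channels, we make all the depths positive. These cells can be listed with the oracle $\omega$, and Proposition \ref{prcells} gives (ii).

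Every spectrum is countable, so it is computed by some oracle. This gives the last assertion.
\end{proof}

\section{Examples}

The first two examples prove Corollary \ref{cormain}.

\begin{example}\label{exnoncomp}
Let $(\phi_n)$ be the standard enumeration of the partial computable functions with values in $\{0,1\}$. Let $M$ run all the computations $\phi_n(n)$ in parallel, and halt when it finds an $n$ with $\phi_n(n)=\omega_n$. Then $\mathcal P_M$ is non-empty. It has no computable point, since $\omega=\phi_n$ would give $\phi_n(n)=\omega_n$. So the associated measure is spectral, and every computable orthogonal family of exponentials in its $L^2$-space is incomplete.

The oracles which compute a point of $\mathcal P_M$ form a set of measure zero \cite{JS72}. We recall the reason. Otherwise, by the Lebesgue density theorem, a single algorithm would succeed with probability greater than $3/4$. For each $n$, one could then search for a bit which this algorithm outputs in position $n$ with probability greater than $1/4$, and these bits would form a computable point of $\mathcal P_M$. By Theorem \ref{thmain}(i), no randomized algorithm lists a spectrum with positive probability.
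\end{example}

\begin{example}
Let $M$ ignore $\omega$ and run a given program. The associated measure is spectral if and only if the program does not halt. The programs which do not halt are not recursively enumerable, so neither are the spectral pairs $(N,B)$.

In particular, the program may search for a contradiction in ZFC. If ZFC is consistent, we obtain a self-similar measure which is spectral, but whose spectrality cannot be proved in ZFC, by G\"odel's second incompleteness theorem.
\end{example}

\begin{example}
For the measure of Example \ref{exnoncomp}, the constructions with row coisometries from section 2 still apply, and they give a computable frame. Apply a vector state to the second factor in Theorem \ref{thdigits}(i). We get
$$\sum_\alpha w_\alpha\,v_A(\xi_\alpha)v_A(\xi_\alpha)^*=I,\qquad w_\alpha\geq0,$$
with one specified weight equal to $1$. This is a finite system of linear equations and inequalities with algebraic coefficients, so it has an algebraic solution. Taking tensor products with the sign vectors of $L_0\cup L_1$ in the other four channels, we obtain an identity \eqref{eqscalar} for $B$. Proposition \ref{prcells} now gives a computable frame of weighted exponentials.

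Thus this measure has a frame which is generated by finite data, and it has orthonormal bases of exponentials, but no algorithm can list any of these bases.
\end{example}

\end{document}
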